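\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Percolation Laws for Nodal Domains]
{Percolation Laws for the Nodal Domains of Quantized Linear Maps of the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nodal domains of Hecke eigenfunctions of time reversal symmetric
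cat maps on $\bbT^{2d}$, when Planck's constant is the inverse of a large prime.
We prove that every such eigenfunction, outside one joint eigenspace of dimension
at most $2^d$, has the local sign statistics of independent site percolation.
This requires that the map have no proper invariant rational symplectic subspace,
and it fails otherwise. We deduce an asymptotic formula for the number of nodal
domains. For $d=2$ we obtain Cardy's formula and convergence of nodal lines to
$\mathrm{SLE}_6$, in windows whose size is a power of the logarithm of the prime.
For large $d$, along the primes satisfying an irreducibility condition, we show
that there are exactly two giant nodal domains.
\end{abstract}
\maketitle

\section*{Introduction}
Eigenfunctions of a chaotic system are expected to resemble random functions
\cite{Be}. Quantum unique ergodicity is the coarsest form of this expectation,
since it only concerns the mass of an eigenfunction on fixed open sets. Kelmer
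\cite{K} settled that question for the desymmetrized linear maps of the
multidimensional torus. Here we test the same eigenfunctions against a much finer
prediction, which concerns the geometry of their nodal domains.

\subsection*{The percolation model}
Blum, Gnutzmann and Smilansky \cite{BGS} proposed nodal statistics as a signature
of chaos, and Bogomolny and Schmit \cite{BS} conjectured that in two dimensions
these statistics are those of critical percolation. The number of nodal domains
should then be asymptotically proportional to the number of states, and the nodal
lines should have a conformally invariant scaling limit.

A counting law was proved by Nazarov and Sodin for random spherical harmonics
\cite{NS}, and Bourgain transferred such a law to certain deterministic
eigenfunctions of the flat torus, an integrable system \cite{Bo}. For arithmetic
hyperbolic surfaces with a reflection there are lower bounds on the number of
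nodal domains \cite{GRS,JJ}, far below the predicted order. In dimension at least
three one expects two giant domains, and unbounded nodal components are known to
exist for a class of Gaussian fields \cite{DRRV}. We know of no published proof of
any of these predictions for the eigenfunctions of a fixed chaotic system.

\subsection*{Quantum maps}
A quantized map of $\bbT^{2d}$ acts on functions on $(\Z/N\Z)^d$ \cite{HB}. If it
has time reversal symmetry, its eigenfunctions may be taken real. A \emph{nodal
domain} of $\psi$ is then a connected component of $\{\psi>0\}$ or of
$\{\psi<0\}$. Keating, Mezzadri and Monastra studied these for $d=1$ \cite{KMM}.
For $d=2$, Keating, Marklof and Williams \cite{KMW} joined the sites into a
triangular lattice and observed that random matrix theory predicts critical site
percolation. For perturbed cat maps they found numerical agreement with the
percolation values of the nodal count and of the area exponent, with Cardy's
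formula, and with $\mathrm{SLE}_6$. They set the linear maps aside, because
arithmetic symmetries place these outside random matrix theory.

As in \cite{KMW}, for $d=2$ the neighbours of $x$ are $x\pm e_1$, $x\pm e_2$ and
$x\pm(e_1-e_2)$, and we draw $\Z^2$ as the equilateral triangular lattice. For
$d\neq2$ the neighbours of $x$ are the points $x\pm e_i$.

\subsection*{Hecke eigenfunctions}
The arithmetic symmetries are the Hecke operators of Kurlberg and Rudnick
\cite{KR1}, defined in all dimensions in \cite{K}. When $N=p$ is prime, they are
the operators of the Weil representation attached to the centralizer of the map in
$\Sp(2d,\F_p)$. Their joint eigenfunctions do not look like eigenvectors of a
random matrix. For $d=1$ they are uniformly bounded \cite{KR2,Ku,GH}, and at split
primes their absolute values follow a semicircle law \cite{KR2}. We show that
their signs nevertheless obey the percolation model.

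\subsection*{Results}
Fix a quantizable matrix $A\in\Sp(2d,\Z)$ with distinct eigenvalues, and assume it
is \emph{reversible}: $RAR=A^{-1}$ for $R=\mathrm{diag}(I,-I)$. This means that
\[A=\begin{pmatrix}E&F\\G&E^t\end{pmatrix},\qquad F=F^t,\quad G=G^t.\]
Write $P_E$ for the characteristic polynomial of $E$. Its roots are the numbers
$(\lambda+\lambda^{-1})/2$, with $\lambda$ an eigenvalue of $A$. Hence $P_E$ is
irreducible over $\Q$ exactly when $A$ has no nonzero proper invariant rational
subspace that is symplectic.

For large $p$ the Hecke group is a product of cyclic groups of even order, one for
each irreducible factor of $P_E$ modulo $p$. Every joint eigenspace has a real
basis. We call a nonzero real Hecke eigenfunction \emph{regular} unless its
character restricts to the quadratic character on every one of these factors. This
excludes at most one joint eigenspace, of dimension at most $2^d$ (see section
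\ref{sHECKE}).

Put
\[\Lambda=\Z^d\cap[-\log p,\log p]^d,\qquad m_p=\frac{\log p}{10\log\log p}.\]
An \emph{exploration} is a deterministic procedure that reads the values of a
configuration $\sigma:\Z^d\to\{+,-\}$ at distinct sites of $\Lambda$. It may choose
each site in the light of the earlier values, and it stops after at most $m_p$
steps. Its \emph{record} is the list of values read. For a real function $\psi$ and
$x\in\F_p^d$, let $\sigma_x(h)=+$ if $\psi(x+h)>0$, and $\sigma_x(h)=-$ otherwise.
Probabilities concerning $\psi$ always refer to a uniformly chosen $x$. By
\emph{percolation} we mean independent fair signs on $\Z^d$.

\begin{thm}\label{tLOCAL}
Suppose $P_E$ is irreducible over $\Q$, and let $\psi$ be any regular Hecke
eigenfunction for a large prime $p$. For every exploration, the total variation
distance between its record on $\sigma_x$ and its record on percolation is
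$O_A(1/\log p)$. The probability that $\psi$ has a zero in $x+\Lambda$ is
$O_A(p^{-1/5})$.

If $P_E$ is reducible, the first assertion fails for all large $p$, already for an
exploration of four fixed sites.
\end{thm}

Let $\kappa_d>0$ be the expectation, in percolation, of the reciprocal of the size
of the sign cluster containing the origin.

\begin{thm}\label{tCOUNT}
If $P_E$ is irreducible over $\Q$, then every regular Hecke eigenfunction has
\[\Big(\kappa_d+O_A\Big(\frac{\log\log p}{\log p}\Big)\Big)p^d\]
nodal domains.
\end{thm}

For $d=2$ percolation is critical, and conformal invariance appears.

\begin{thm}\label{tSLE}
Let $d=2$, let $P_E$ be irreducible over $\Q$, and choose any regular Hecke
eigenfunction for each large prime $p$. Fix a simple polygon $\Omega$ and
$\epsilon>0$, and let $L=L(p)\to\infty$ with $L\le(\log p)^{4/7-\epsilon}$.
\begin{enumerate}
\item Given two disjoint arcs of $\partial\Omega$, the probability that the
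corresponding arcs of $x+L\Omega$ are joined, inside this set, by a path on which
$\psi>0$ converges to the value given by Cardy's formula.
\item Given two points of $\partial\Omega$, put the sign $+$ on one boundary arc
between them and $-$ on the other. The resulting nodal line across $x+L\Omega$,
rescaled to $\Omega$, converges in law to chordal $\mathrm{SLE}_6$.
\item If $M\to\infty$ and $M\le m_p/10$, the proportion of sites lying in nodal
domains of area greater than $M$ is $M^{-5/91+o(1)}$.
\end{enumerate}
\end{thm}

The linear map that is perturbed in \cite{KMW} has $P_E=t^2-8t+8$, so theorems
\ref{tLOCAL}--\ref{tSLE} apply to it.

For $d\ge3$ percolation is supercritical. Let $\rho_d>0$ be the probability that
the origin lies in an infinite positive cluster. A local law cannot produce a giant
domain, because a vanishing proportion of the sites suffices to cut the torus into
small pieces. In high dimensions we can rule out such cuts.

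\begin{thm}\label{tGIANT}
There is an absolute constant $d_0$ with the following property. Let $d\geq d_0$,
and let $p\to\infty$ through primes modulo which $P_E$ is irreducible. Then every
regular Hecke eigenfunction has one positive and one negative nodal domain of size
$(\rho_d+o(1))p^d$, and each of its other nodal domains has size $o(p^d)$.
\end{thm}

By Chebotarev's theorem these primes have positive density when the Galois group of
$P_E$ contains a $d$-cycle.

\begin{rem}
These results fall short of the full percolation conjecture. In theorem \ref{tSLE}
the windows are much smaller than the torus, whereas \cite{KMW} concerns crossings
of the whole lattice. We do not treat the fluctuations of the nodal count,
composite $N$, or eigenfunctions that are not Hecke eigenfunctions. Theorem
\ref{tGIANT} should hold for all $d\geq3$ and all large primes once $P_E$ is
irreducible over $\Q$, but our proof needs both of its restrictions.
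\end{rem}

\begin{rem}
The reduction to $\SL_2$ follows \cite[section 4]{K}. Hecke eigenfunctions were
expressed through exponential sums and sheaves in \cite{KR2,Ku,GH}. Passing from
the independence of translated sheaves to the randomness of signs is the method of
Fouvry, Michel, Rivat and S\'ark\"ozy for Kloosterman sums \cite{FMRS}; see also
\cite{FKM}. We establish this independence for Hecke eigenfunctions of both split
and nonsplit tori, with an error that grows only exponentially in the number of
translates. That growth is slow enough to carry the standard renormalization scheme
of supercritical percolation to a scale where isoperimetry takes over.
\end{rem}

\subsection*{Outline}
In section \ref{sHECKE} we factor Hecke eigenfunctions into functions on finite
fields. In section \ref{sIND} we prove that the translates of a factor are
independent. Theorem \ref{tLOCAL} is proved in section \ref{sLOCAL}, theorems
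\ref{tCOUNT} and \ref{tSLE} in section \ref{sNODAL}, and theorem \ref{tGIANT} in
section \ref{sGIANT}.

\section{Time Reversal and the Hecke Group}\label{sHECKE}
From now on $p\geq11$, and $p$ does not divide the discriminant of the
characteristic polynomial of $A$. For a finite field $k$ of characteristic $p$ we
write $e_k(t)=\exp(2\pi i\,\Tr_{k/\F_p}(t)/p)$, and $\eta$ denotes the quadratic
character of $k^*$. Matrices act on row vectors.

\subsection{The Weil representation}
For $n=(n_1,n_2)\in\F_p^{2d}$, let $T(n)$ act on $\calH_p=L^2(\F_p^d)$ by
\[T(n)\psi(x)=e_{\F_p}\big(\tfrac12n_1\cdot n_2+n_2\cdot x\big)\,\psi(x+n_1).\]
The Weil representation is the unique representation $U$ of $\Sp(2d,\F_p)$ on
$\calH_p$ with $U(B)^{-1}T(n)U(B)=T(nB)$; see \cite{Ge} and \cite[section 1]{K}.
The propagator is $U(A)$, and the Hecke operators are the $U(B)$ with $B$ commuting
with $A$ modulo $p$.

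The same definition with $e_k$ gives the Weil representation of $\SL_2(k)$ on
$L^2(k)$. The matrix $\mathrm{diag}(t,t^{-1})$ acts by
$\phi(x)\mapsto\eta(t)\phi(tx)$. A matrix
$B=\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)$ with $c\neq0$ acts
by the kernel
\begin{equation}\label{eKERNEL}
U(B)(x,y)=\frac{\gamma\,\eta(c)}{\sqrt{|k|}}\;
e_k\Big(\frac{ax^2-2xy+a'y^2}{2c}\Big),
\end{equation}
where $|\gamma|=1$ and $\gamma$ depends only on $k$.

\subsection{Reduction to one variable}
For $\Delta\in k^*$ consider the torus
\[C_\Delta(k)=\left\{\begin{pmatrix}a&\Delta c\\c&a\end{pmatrix}:
a,c\in k,\ a^2-\Delta c^2=1\right\}\subset\SL_2(k).\]
The polynomial $P_E$ is separable modulo $p$, so $\F_p[E]=\prod_jk_j$ is a product
of fields. A choice of cyclic vector identifies $\F_p^d$ with $\prod_jk_j$ as a
module over this algebra. We write $x=(x_j)$ accordingly.

\begin{lem}\label{lFACTOR}
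There are $\Delta_j\in k_j^*$ such that the Hecke group is
$\prod_jC_{\Delta_j}(k_j)$, acting on $\calH_p=\bigotimes_jL^2(k_j)$ through the
Weil representations of the groups $\SL_2(k_j)$.
\end{lem}
\begin{proof}
Identify the space of the $n_1$ with $\prod k_j$ as above, and the space of the
$n_2$ with $\prod k_j$ so that $n_1\cdot n_2$ becomes the trace form. Then $T(n)$
is the tensor product of the corresponding operators over the fields $k_j$. The
group $\prod\SL_2(k_j)$ has no nontrivial characters, so the restriction of $U$ to
it is the tensor product of the Weil representations.

The matrix $A+A^{-1}=\mathrm{diag}(2E,2E^t)$ is multiplication by a generator of
$\prod k_j$. Therefore $A$ and its centralizer lie in $\prod\SL_2(k_j)$. Each
component of $A$ has the form
$\left(\begin{smallmatrix}a&b\\c&a\end{smallmatrix}\right)$, and $bc=a^2-1\neq0$
because the eigenvalues are distinct. Its centralizer is $C_{b/c}(k_j)$.
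\end{proof}

The next lemma is the only place where irreducibility over $\Q$ is used.

\begin{lem}\label{lSHORT}
If $P_E$ is irreducible over $\Q$ and $p$ is large, then each of the maps
$h\mapsto h_j$ is injective on $\Lambda$.
\end{lem}
\begin{proof}
Let $h\neq0$ be a difference of two points of $\Lambda$. By irreducibility the
determinant of $h,hE,\dots,hE^{d-1}$ is a nonzero integer. It is
$O_A((\log p)^d)$, hence prime to $p$. So $h$ generates the module $\prod k_j$, and
no $h_j$ vanishes.
\end{proof}

\subsection{Hecke eigenspaces}\label{sEIGEN}
Let $\chi_2$ be the quadratic character of the cyclic group $C=C_\Delta(k)$, and
let $\calH_\chi\subset L^2(k)$ be the eigenspace of a character $\chi$. By
\cite[section 4]{K}, $\dim\calH_\chi=1$ for $\chi\neq\chi_2$, while
$\dim\calH_{\chi_2}$ is $2$ if $\Delta$ is a square and $0$ otherwise.

Complex conjugation carries $T(n)$ to $T(nR)$, and hence $U(B)$ to $U(RBR)$. For
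$B\in C$ we have $RBR=B^{-1}$. It follows that each $\calH_\chi$ is stable under
conjugation, and so has a real basis.

When $\Delta=\delta^2$ the eigenfunctions are explicit. With
\[M=\begin{pmatrix}1/2&-\delta\\1/(2\delta)&1\end{pmatrix}\]
we have $M^{-1}BM=\mathrm{diag}(t,t^{-1})$ for $B\in C$, where $t=a+\delta c$. Use
$t$ to regard $\chi$ as a character of $k^*$, and put $\xi=\eta\chi$. If
$\chi\neq\chi_2$, then $\xi$ is nontrivial and $U(M)\xi$ spans $\calH_\chi$. By
(\ref{eKERNEL}) this function is a nonzero multiple of
\begin{equation}\label{eK}
K_{\delta,\xi}(x)=\frac1{\sqrt{|k|}}\sum_{y\in k^*}\xi(y)\,
e_k\big(\delta(\tfrac12x^2-2xy+y^2)\big).
\end{equation}
Changing $\delta$ to $-\delta$ inverts $t$, so $K_{-\delta,\bar\xi}$ is
proportional to $K_{\delta,\xi}$. If $\chi=\chi_2$, we apply $U(M)$ to the delta
function at $0$ and to the constant function, and find that $\calH_{\chi_2}$ is
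spanned by the two functions $e_k(\pm\delta x^2/2)$.

A regular Hecke eigenfunction, with character $\prod\chi_j$, therefore has the form
\begin{equation}\label{ePROD}
\psi(x)=\Phi\big((x_j)_{j\notin S}\big)\prod_{j\in S}\psi_j(x_j).
\end{equation}
Here $S\neq\emptyset$ is the set of $j$ for which the $j$th character is not the
quadratic one, $\psi_j$ is a real generator of the $j$th eigenspace, and $\Phi$ is
a nonzero real combination of the products
$\prod_{j\notin S}e_{k_j}(\pm\delta_jx_j^2/2)$.

\section{Independence of Translates}\label{sIND}
Write $X_n(\theta)=\sin((n+1)\theta)/\sin\theta$ for the irreducible characters of
$\mathrm{SU}(2)$. The arithmetic input to all four theorems is the following
estimate.

\begin{prop}\label{pIND}
Let $q$ be a power of $p$, let $\chi\neq\chi_2$ be a character of $C_\Delta(\F_q)$,
and let $\psi$ be a real generator of $\calH_\chi$. There are a real number
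$c_\psi\neq0$ and angles $\theta_x\in[0,\pi]$ such that
$\psi(x)=c_\psi\cos\theta_x$ for all but at most two $x\in\F_q$, and
\begin{equation}\label{eIND}
\Big|\sum_{x\in\F_q}\prod_{i=1}^mX_{n_i}(\theta_{x+h_i})\Big|
\le\sqrt q\,\prod_{i=1}^m(n_i+1)
\end{equation}
whenever $h_1,\dots,h_m\in\F_q$ are distinct and the $n_i\geq 0$ are not all zero.
\end{prop}

Fix a prime $\ell\neq p$ and an isomorphism $\bar\Q_\ell\cong\mathbb C$. We write
$\calL_f$ for the Artin--Schreier sheaf of a function $f$, $\calL_\xi$ for the
sheaf of a character $\xi$, and $t_\calF$ for the trace function of $\calF$. We use
the trace formula and Deligne's theorem on weights \cite{De} freely.

\subsection{Sheaves for the split torus}
We begin with a standard consequence of Deligne's theorem.

\begin{lem}\label{lPROP}
Let $\calF,\calG$ be lisse and pure of weight $0$ on a dense open subset $V$ of
$\bbA^1$ over a finite field $k_0$, with $\calF$ geometrically irreducible. Suppose
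that for every finite extension $k/k_0$ we have $t_\calG=c_kt_\calF$ on $V(k)$ for
some constant $c_k$. Then $\calG$ is geometrically a direct sum of copies of
$\calF$.
\end{lem}
\begin{proof}
By purity $\calG$ is geometrically semisimple. Let $\calG'$ be the sum of its
geometric isotypic components other than that of $\calF$; it is defined over $k_0$.
Put $\langle f,g\rangle=|k|^{-1}\sum_{V(k)}f\bar g$. As $|k|\to\infty$ we have
$\langle t_\calF,t_\calF\rangle\to1$, so the $c_k$ are bounded. Also
$\langle t_\calF,t_{\calG'}\rangle\to0$, and therefore
$\langle t_\calG,t_{\calG'}\rangle\to0$. On the other hand, this last quantity is
$\sum_{i=1}^r\alpha_i^{[k:k_0]}+o(1)$, where $|\alpha_i|=1$ and $r$ is the
dimension of the space of geometric maps $\calG'\to\calG$. Such a power sum tends
to zero only if $r=0$. Hence $\calG'=0$.
\end{proof}

\begin{lem}\label{lSHEAF}
Let $\delta\in k_0^*$ and let $\xi$ be a nontrivial character of $k_0^*$. There is
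a lisse sheaf $\calF=\calF_{\delta,\xi}$ on $\bbA^1$ over $k_0$, of rank $2$ and
pure of weight $0$, whose trace function over each finite extension $k$ is
$-K_{\delta,\xi\circ N_{k/k_0}}$. Both of its slopes at infinity equal $2$. For
distinct $h_1,\dots,h_m$, the direct sum of the translates $\calF(x+h_i)$ has
geometric monodromy group $\SL_2^m$.
\end{lem}
\begin{proof}
Take the Fourier transform of $\calL_\xi\otimes\calL_{\delta y^2}$, pull it back by
$x\mapsto-2\delta x$, tensor with $\calL_{\delta x^2/2}$, and normalize the weight.
The input has rank one, is tamely ramified at $0$, and has slope $2$ at infinity.
By the basic properties of the Fourier transform \cite[section 7.3]{Ka}, the result
$\calF$ is lisse on $\bbA^1$, of rank $2$, pure and geometrically irreducible. Its
trace function is as stated.

By Laumon's principle of stationary phase \cite[section 7.4]{Ka}, the ramification
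at $0$ contributes a tame summand of rank one to the Fourier transform at infinity.
Thus the character of $\calL_{\delta x^2/2}$ occurs in the action of wild inertia
at infinity on $\calF$. By lemma \ref{lPROP} and the observation following
(\ref{eK}), $\calF$ is geometrically isomorphic to $\calF_{-\delta,\bar\xi}$, so
the character of $\calL_{-\delta x^2/2}$ occurs as well. These two characters are
distinct, and so they account for the whole action.

In particular both slopes are $2$, and $\det\calF$ is tame at infinity. The affine
line has no nontrivial geometric covering that is tame at infinity. Hence the
geometric monodromy group lies in $\SL_2$, and it has no nontrivial finite quotient
of order prime to $p$. A proper irreducible closed subgroup of $\SL_2$ is the
normalizer of a torus, or a binary dihedral, tetrahedral, octahedral or icosahedral
group. Each of these has a nontrivial quotient of order dividing $120$. The group
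is therefore $\SL_2$.

By the Goursat--Kolchin--Ribet criterion \cite[proposition 1.8.2]{Ka}, a direct sum
of $m$ rank two sheaves with group $\SL_2$ has group $\SL_2^m$, unless two of them
are geometrically isomorphic up to a rank one twist. Suppose this happens for the
translates by $h\neq h'$. The ratio of the two wild characters is unaffected by a
twist, so $\calL_f$ is tame at infinity for one of the polynomials
\[f=\delta(x+h)^2\pm\delta(x+h')^2.\]
Both have degree $1$ or $2$, which is prime to $p$. This is a contradiction.
\end{proof}

\subsection{Descent to the nonsplit torus}
\begin{lem}\label{lDESC}
In the setting of proposition \ref{pIND}, there is a lisse sheaf $\calF_0$ on
$\bbA^1$ over $\F_q$, pure of weight $0$ and geometrically isomorphic to some
$\calF_{\delta,\xi}$, such that $\psi$ is a constant multiple of $t_{\calF_0}$
outside a set of at most two points. Moreover $\psi$ does not vanish identically
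outside this set.
\end{lem}
\begin{proof}
If $\Delta$ is a square this follows from (\ref{eK}). Assume it is not, and write
$C=C_\Delta$ and $\Delta=\delta^2$ with $\delta\in\F_{q^2}$. Normalize
$\sum\psi(x)^2=1$. Then $\psi(x)\psi(y)$ is the kernel of the projection
\[\frac1{q+1}\sum_{B\in C(\F_q)}\bar\chi(B)U(B).\]
By (\ref{eKERNEL}), $\psi(x)^2\le2/(q+1)+q^{-1/2}<1/2$, so $\psi$ is not supported
on two points. Fix $y_0$ with $\psi(y_0)\neq0$, and let
$V=\bbA^1\setminus\{\pm y_0\}$. For $x\in V(\F_q)$ the elements $B=\pm I$
contribute nothing, and
\begin{equation}\label{ePROJ}
\psi(x)\psi(y_0)=\frac{\gamma}{(q+1)\sqrt q}
\sum_{B\neq\pm I}\bar\chi(B)\,\eta(c)\,e_{\F_q}(f_x(B)),
\end{equation}
where
\[f_x(B)=\frac{(a+1)(x-y_0)^2+(a-1)(x+y_0)^2}{4c}.\]

The summand is the trace function of the rank one sheaf
$\calL_{\bar\chi}\otimes\calL_{\eta(c)}\otimes\calL_{f_x}$ on
$C\setminus\{\pm I\}$, where $\calL_{\bar\chi}$ is defined by the Lang isogeny.
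Over $\F_{q^2}$, the coordinate $t=a+\delta c$ identifies this curve with the
projective line minus $\{0,\infty,1,-1\}$. Let $N:C(\F_{q^2})\to C(\F_q)$ be the
norm, and put $\xi=\eta\cdot(\chi\circ N)$, a character of $\F_{q^2}^*$. Since $N$
is onto and $\chi\neq\chi_2$, the character $\xi$ is nontrivial.

For $x\in V$, the function $f_x$ has simple poles at $t=\pm1$ and no other poles.
The function $c=(t-t^{-1})/(2\delta)$ has simple poles at $t=0,\infty$. Our sheaf
thus has Swan conductor $1$ at $t=\pm1$, and nontrivial tame monodromy $\xi^{\pm1}$
at $t=0,\infty$. Its compactly supported cohomology is concentrated in degree one,
has dimension $4$, and is pure of weight $1$. The Swan conductors do not depend on
$x$, so these groups form a lisse sheaf on $V$ \cite{La}. Let $\calG$ be this
sheaf, normalized to weight $0$. By (\ref{ePROJ}), $\psi$ is a multiple of
$t_\calG$ on $V(\F_q)$.

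Let $k$ be a finite extension of $\F_{q^2}$. The computation giving (\ref{ePROJ}),
now in the Weil representation of $\SL_2(k)$, shows that $t_\calG$ on $V(k)$ is a
multiple of a column of the projection for the torus $C(k)$ and the character
obtained from $\chi$ by the norm. This torus is split, and by section \ref{sEIGEN}
the image of the projection is spanned by the trace function of
$\calF=\calF_{\delta,\xi}$. Lemma \ref{lPROP} now gives a geometric isomorphism
$\calG\cong\calF\otimes W$, with $W$ a vector space of dimension $2$.

A Frobenius element of $\pi_1(V)$ over $\F_q$ normalizes the geometric fundamental
group. By Schur's lemma it acts on $\calF\otimes W$ as a tensor product
$g_1\otimes g_2$. If $w$ is an eigenvector of $g_2$, then $\calF_0=\calF\otimes w$
is a subsheaf of $\calG$ defined over $\F_q$, and $\calG/\calF_0$ is a constant
twist of $\calF_0$. Hence $t_\calG$ is a multiple of $t_{\calF_0}$ on $V(\F_q)$.
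Finally, $\calF_0$ is geometrically isomorphic to $\calF$, so it is unramified at
$\pm y_0$ and extends to a lisse sheaf on $\bbA^1$.
\end{proof}

\subsection{Proof of proposition \ref{pIND}}
The determinant of $\calF_0$ is geometrically trivial. After a constant twist of
absolute value one it is trivial, and the eigenvalues of Frobenius at $x\in\F_q$
are $e^{\pm i\theta_x}$ for some $\theta_x\in[0,\pi]$. By lemma \ref{lDESC},
$\psi(x)=c_\psi\cos\theta_x$ outside two points. The constant is real and nonzero,
because $\psi$ is real and does not vanish identically there.

The sum in (\ref{eIND}) is the sum of the trace function of
$\bigotimes_i\mathrm{Sym}^{n_i}\calF_0(x+h_i)$. This sheaf is lisse on $\bbA^1$,
pure of weight $0$, and of rank $r=\prod(n_i+1)$. By lemma \ref{lSHEAF} it is
geometrically irreducible and nontrivial, so only $H^1_c$ can be nonzero. Its
slopes at infinity are at most $2$, so the Euler--Poincar\'e formula gives
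$\dim H^1_c\le2r-r=r$. Deligne's theorem yields (\ref{eIND}).\qed

\section{The Local Law}\label{sLOCAL}
\subsection{Sign patterns of one factor}
\begin{lem}\label{lDOM}
In the setting of proposition \ref{pIND}, let $D\geq1$ be an integer, let
$h_1,\dots,h_m\in\F_q$ be distinct, and let $\varepsilon_1,\dots,\varepsilon_m$ be
signs. The proportion of $x\in\F_q$ such that
$\varepsilon_i\cos\theta_{x+h_i}\geq0$ for all $i$ is at most
\[2^{-m}(1+4/D)^m+(8D)^mq^{-1/2}.\]
The proportion of $x$ with $\psi(x)=0$ is $O(q^{-1/4})$.
\end{lem}
\begin{proof}
Selberg's construction \cite[chapter 1]{Mo} gives an even trigonometric polynomial
$P(\theta)=\sum_{|n|\le D}s_ne^{in\theta}$ that majorizes the indicator function of
$\{\cos\theta\geq0\}$, and whose mean exceeds that of the indicator by $1/(D+1)$.
It follows that $|s_n|\le2/(|n|+1)$. We have $P=\sum_{n=0}^Da_nX_n$ with
$a_n=s_n-s_{n+2}$, so
\[\sum_n(n+1)|a_n|\le8D,\qquad
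a_0=\frac1{2\pi}\int_0^{2\pi}P(\theta)\,2\sin^2\theta\,d\theta\le\frac12+\frac2D.\]
The same bounds hold for $P(\pi-\theta)$, which majorizes the indicator function of
$\{\cos\theta\le0\}$. Multiply the $m$ appropriate majorants, expand, and apply
(\ref{eIND}) to every term except the constant one. This proves the first claim.

The function $P(\theta)+P(\pi-\theta)-1$ is nonnegative, and it is at least $1$
when $\cos\theta=0$. Its average over the $\theta_x$ is at most $4/D+16Dq^{-1/2}$.
Taking $D=\lceil q^{1/4}\rceil$ proves the second claim.
\end{proof}

\subsection{Proof of theorem \ref{tLOCAL}}
Write $\psi$ as in (\ref{ePROD}). We first bound the probability that it vanishes.
Each $\psi_j$ vanishes with probability $O(p^{-1/4})$. For $j\notin S$, the
variables $z_j=e_{k_j}(\delta_jx_j^2/2)$ are independent. Each takes any given
value with probability at most $2/p$, because $\Tr(\delta_jx_j^2)$ is a
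nondegenerate quadratic form over $\F_p$. Now $\Phi\prod z_j$ is a nonzero
polynomial of degree at most $2$ in each $z_j$. By induction on the number of
variables, it vanishes with probability at most $4d/p$.

Fix $j\in S$, and apply proposition \ref{pIND} to $\psi_j$. Let $Z$ be the event
that, for some $h\in\Lambda$, either $\psi(x+h)=0$ or $x_j+h_j$ is one of the two
excluded points. Its probability is $O(|\Lambda|p^{-1/4})=O(p^{-1/5})$.

Consider a possible record of length $m\le m_p$. It prescribes the signs at $m$
specified sites of $\Lambda$, and it has probability $2^{-m}$ in percolation.
Condition on all the coordinates of $x$ other than $x_j$. Outside $Z$, the record
then prescribes the sign of $\cos\theta_{x_j+h_j}$ for each of these sites $h$. The
shifts $h_j$ are distinct by lemma \ref{lSHORT}. By lemma \ref{lDOM}, the
probability that this record occurs and $Z$ does not is at most
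\[2^{-m}(1+4/D)^{m_p}+(8D)^{m_p}p^{-1/2}.\]
Take $D=\lceil(\log p)^2\rceil$. Then $(1+4/D)^{m_p}=1+O(1/\log p)$. There are at
most $2^{m_p}$ records, and $(16D)^{m_p}=p^{1/5+o(1)}$. So the probability of any
set of records exceeds its probability in percolation by at most $O(1/\log p)$.
This is the required bound on the total variation distance.

Now let $P_E=fg$ be a nontrivial factorization over $\Q$. Choose nonzero
$u,v\in\Z^d$ with $uf(E)=0$ and $vg(E)=0$. As $f$ and $g$ are coprime modulo $p$,
for each $j$ one of $u_j,v_j$ is zero. If none of the characters of $\psi$ is the
quadratic one, then $\psi$ is a product of functions of the $x_j$, and
\[\psi(x)\psi(x+u+v)=\psi(x+u)\psi(x+v).\]
With probability $1-o(1)$ these four values are nonzero, and then the product of
their signs is $+$. In percolation that event has probability $1/2$.\qed

\section{Nodal Counts and Nodal Lines}\label{sNODAL}
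\subsection{Proof of theorem \ref{tCOUNT}}
Let $\calD_x$ be the nodal domain containing $x$. The number of nodal domains is
\[\sum_{\psi(x)\neq0}\frac1{|\calD_x|}.\]
Let $g$ be the degree of the lattice and $M=\lfloor(m_p-1)/g\rfloor$. Omitting the
terms with $|\calD_x|>M$ changes the sum by at most $p^d/M$. A breadth first search
from the origin either finds the whole sign cluster or shows that it has more than
$M$ sites, after reading at most $1+gM$ sites of $\Lambda$. If $\psi$ has no zero
in $x+\Lambda$, this search on $\sigma_x$ determines $\min(|\calD_x|,M+1)$.

By theorem \ref{tLOCAL}, the truncated sum divided by $p^d$ is within
$O(1/\log p)$ of the truncated expectation in percolation. The latter is
$\kappa_d+O(1/M)$.\qed

\subsection{Proof of theorem \ref{tSLE}}
We use three known facts about critical site percolation on the triangular lattice.
\begin{itemize}
\item Crossing probabilities converge to Cardy's formula, and the interface between
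two boundary points converges to $\mathrm{SLE}_6$ \cite{Sm,CN}.
\item The probability that paths of both signs lead from the neighbours of a site
to distance $r$ is $r^{-1/4+o(1)}$ \cite{SW}.
\item The probability that the cluster of the origin has more than $M$ sites is
$M^{-5/91+o(1)}$ \cite{Ke,LSW}.
\end{itemize}

The interface in $L\Omega$ is traced by reading only the sites adjacent to it. If
such a site is at distance $r$ from the boundary, then paths of both signs lead
from its neighbours to that distance. A polygon contains $O(L)$ sites at distance
between $r$ and $r+1$ from its boundary. In percolation the expected number of
sites read is therefore at most
\[O(L)\sum_{1\le r\ll L}r^{-1/4+o(1)}=L^{7/4+o(1)}=o(m_p).\]
So, with probability $1-o(1)$, the tracing ends within $m_p$ steps. Stopped at that
time it is an exploration, since the sites of $L\Omega$ lie in $\Lambda$. By
theorem \ref{tLOCAL}, the interfaces of $\sigma_x$ and of percolation are at total
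variation distance $o(1)$. This proves (2).

A crossing event is decided by tracing one such interface and noting which boundary
arc it meets first, so (1) follows in the same way. For (3), the search used for
theorem \ref{tCOUNT} shows that the proportion in question differs from its
percolation value by $O(1/\log p)$, which is negligible.\qed

\section{Giant Nodal Domains}\label{sGIANT}
In this section $d\geq4$, the polynomial $P_E$ is irreducible modulo $p$, and
$q=p^d$. Thus $\F_p^d=\F_q$, and proposition \ref{pIND} applies to $\psi$ itself.
It suffices to treat positive domains, since we may replace $\psi$ by $-\psi$. Call
a site of $\Z^d$ \emph{open} if its sign is $+$. For $\psi$ this means that $\psi$
is positive at its reduction modulo $p$.

We renormalize inside coordinate subspaces of dimension $3$ and $4$. The constants
are then independent of $d$, while the saving $q^{-1/2}$ improves as $d$ grows.

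\subsection{Good cubes}
Distances are measured in the supremum norm. An open path is \emph{$r$-long} if its
diameter is at least $r$. For a set $I$ of three or four coordinate directions, let
$Q_I(x,r)$ be the cube of radius $r$ about $x$ in $x+\Z^I$. We say that $(x,r)$ is
\emph{$I$-good} if
\begin{enumerate}
\item[(a)] $Q_I(x,r)$ contains an $r$-long path, and
\item[(b)] any two $r$-long paths in $Q_I(x,2r)$ are joined by an open path in
$Q_I(x,4r)$.
\end{enumerate}
Otherwise it is \emph{$I$-bad}. This depends only on the signs in $Q_I(x,4r)$.

The critical probability for site percolation on $\Z^3$ is less than $1/2$
\cite{CR}. In supercritical site percolation, with probability tending to one, a
large cube contains a crossing cluster and no other cluster whose diameter is a
fixed fraction of its side \cite{PP}; see also \cite[section 7.4]{Gr}. Hence in
percolation $(0,r)$ is $I$-good with probability tending to one as $r\to\infty$.

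\begin{lem}\label{lSTEP}
Let $r'=100r$ and $\Gamma=(x+r\Z^I)\cap Q_I(x,3r')$.
\begin{enumerate}
\item If $(x,r')$ is $I$-bad, there are $y,y'\in\Gamma$ at distance at least $9r$
such that $(y,r)$ and $(y',r)$ are both $I$-bad.
\item If $(y,r)$ is $I$-good for all $y\in\Gamma$, then every $r$-long path in
$Q_I(x,2r)$ is connected to an $r'$-long path in $Q_I(x,r')$.
\end{enumerate}
\end{lem}
\begin{proof}
We omit $I$. Let $y,y'$ be good points that are adjacent in the grid $\Gamma$. An
$r$-long path in $Q(y,r)$ lies in $Q(y',2r)$ too. So all $r$-long paths in
$Q(y,2r)$ and in $Q(y',2r)$ are connected to each other inside
$Q(y,4r)\cup Q(y',4r)$.

Suppose that no two bad points of $\Gamma$ are at distance $9r$ or more. Then they
all lie in a cube $Q_0$ of side $8r$. The grid $\Gamma\setminus Q_0$ is connected,
so the $r$-long paths in the cubes $Q(y,2r)$, for $y\in\Gamma\setminus Q_0$, all
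belong to one open cluster of $Q(x,4r')$.

An $r'$-long path in $Q(x,2r')$ has a site $z$ at distance more than $r$ from
$Q_0$. A nearest grid point $y$ to $z$ lies outside $Q_0$. Following the path from
$z$ until it reaches distance $r$ from $z$ gives an $r$-long path in $Q(y,2r)$.
This proves (b) for $(x,r')$.

For (a), choose a straight segment of $\Gamma$ of length $190r$ that lies in
$Q(x,95r)$ and misses $Q_0$. The connections along it stay in $Q(x,99r)$ and
contain a path of diameter at least $188r$. Thus $(x,r')$ is good, which proves
(1). If there are no bad points, we may take the segment through $x$, and this
proves (2).
\end{proof}

\begin{lem}\label{lBAD}
There are absolute constants $r_0$ and $C_1\geq3$ such that the following holds,
with $r_j=100^jr_0$. If $8r_j<p$, then the probability that $(x,r_j)$ is $I$-bad
for $\psi$ is at most
\[e^{-2^j}+C_1^{2^j}q^{-1/2}.\]
\end{lem}
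\begin{proof}
The grid in lemma \ref{lSTEP} has at most $M_0=601^4$ points. Choose $r_0$ so that,
in percolation, $(0,r_0)$ is bad with probability at most $\beta=1/(2eM_0^2)$, both
for $|I|=3$ and for $|I|=4$. Put $v=(8r_0+1)^4$ and $D=8v$, so that
$(1+4/D)^v\le2$.

If $(x,r_j)$ is bad, repeated use of lemma \ref{lSTEP} gives $2^j$ bad pairs
$(y,r_0)$ whose cubes $Q_I(y,4r_0)$ are disjoint and contained in $Q_I(x,4r_j)$.
There are at most $M_0^{2\cdot2^j}$ choices for their positions relative to $x$.

Fix one choice. The event that all these pairs are bad depends on at most $2^jv$
sites, which are distinct modulo $p$. In percolation it has probability at most
$\beta^{2^j}$. We sum lemma \ref{lDOM} over the sign patterns making up this event,
and allow for the two excluded points of proposition \ref{pIND}. For $\psi$ the
event then has probability at most
\[(2\beta)^{2^j}+(16D)^{2^jv}q^{-1/2}+2^{j+1}v/q.\]
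Multiplying by $M_0^{2\cdot2^j}$ gives the result.
\end{proof}

\subsection{Proof of theorem \ref{tGIANT}}
Let $J$ be the largest integer with $C_1^{2^J}\le q^{1/4}$. Then
$r_J\le r_0(\log q)^7$, so lemma \ref{lBAD} applies for $j\le J$ when $p$ is large.
It shows that $(x,r_J)$ is $I$-bad with probability at most $2q^{-\alpha}$, where
$\alpha=1/(8\log C_1)$. We take for $d_0$ any integer with $d_0\geq4$ and
$\alpha d_0>1$.

\subsubsection*{Construction of the giant domain}
Call $x\in\F_p^d$ \emph{sound} if $(x,r_J)$ is $I$-good for every $I$ of size $3$
or $4$. The number of sites that are not sound is
\[O_d(q^{1-\alpha})=o(p^{d-1}).\]
For sound $x$ and each $I$, all the $r_J$-long paths in $Q_I(x,2r_J)$ lie in one
positive nodal domain. If $I\subset I'$, the domains for $I$ and $I'$ agree. Any
two choices of $I$ are linked by a chain of such inclusions, so the domain does not
depend on $I$. We denote it by $\calD(x)$.

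Suppose $x$ and $x+e_i$ are both sound, and take $I$ containing $i$. An $r_J$-long
path in $Q_I(x,r_J)$ lies in $Q_I(x+e_i,2r_J)$, so $\calD(x)=\calD(x+e_i)$. Thus
$\calD(x)$ is constant on each connected component of the set of sound sites.

A subset $Y$ of the discrete torus with $|Y|\le p^d/2$ has $\gg_d|Y|/p$ boundary
edges. Every boundary edge of a component of sound sites ends at a site that is not
sound. The components of size at most $p^d/2$ therefore have total size
$p\cdot o(p^{d-1})=o(p^d)$. Consequently there is a single positive domain $\calD$
such that $\calD(x)=\calD$ with probability $1-o(1)$.

\subsubsection*{The size of the giant domain}
Fix $\epsilon>0$ and $I=\{1,2,3\}$. By lemma \ref{lBAD}, the hypothesis of lemma
\ref{lSTEP}(2) holds at $x$ for all the scales $r_j$ with $j_0\le j<J$, except with
probability at most
\[M_0\sum_{j\geq j_0}e^{-2^j}+M_0Jq^{-1/4}.\]
So if $j_0$ is fixed and large, and $r=r_{j_0}$, then with probability at least
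$1-\epsilon-o(1)$ every $r$-long path in $Q_I(x,2r)$ lies in $\calD$.

In percolation, $\Z^I$ almost surely contains an infinite open cluster. Enlarging
$j_0$, we may assume that with probability at least $1-\epsilon$ such a cluster
meets $Q_I(0,r)$, and hence contains an $r$-long path in $Q_I(0,2r)$. The infinite
open cluster of $\Z^d$ is almost surely unique \cite[section 8.2]{Gr}. Therefore,
for some fixed $n$, the following event has probability at least
$\rho_d-2\epsilon$: the origin is joined, by an open path in $[-n,n]^d$, to an
$r$-long path in $Q_I(0,2r)$.

This event depends on a fixed finite set of sites. By theorem \ref{tLOCAL} it has
probability at least $\rho_d-2\epsilon-o(1)$ for $\sigma_x$. Hence $x\in\calD$ with
probability at least $\rho_d-3\epsilon-o(1)$. As $\epsilon$ is arbitrary,
$|\calD|\geq(\rho_d-o(1))p^d$.

Finally, for fixed $M$, theorem \ref{tLOCAL} shows that the proportion of sites in
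positive domains of size greater than $M$ converges to the corresponding
probability in percolation. That probability decreases to $\rho_d$ as $M\to\infty$.
It follows that $|\calD|=(\rho_d+o(1))p^d$, and that every other positive domain
has size $o(p^d)$.\qed

\end{document}
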